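\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newcommand\Z{\mathbb{Z}}
\newcommand\E{\mathbb{E}}
\newcommand\Pb{\mathbb{P}}
\newcommand\cS{\mathcal{S}}
\newcommand\cT{\mathcal{T}}
\newcommand\cG{\mathcal{G}}
\newcommand\cN{\mathcal{N}}
\newcommand\cC{\mathcal{C}}
\newcommand\cF{\mathcal{F}}
\newcommand\cE{\mathcal{E}}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\loss}{loss}

\newcommand{\thistheoremname}{}
\newtheorem*{genericthm*}{\thistheoremname}
\newenvironment{namedthm*}[1]
{\renewcommand{\thistheoremname}{#1}\begin{genericthm*}}{\end{genericthm*}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{question}[lemma]{Question}
\numberwithin{equation}{section}

\title{The Stability Problem for solvable groups}
\author{Claude}
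\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a solvable group of derived length $3$ with two finite generating sets, such that the Poisson boundary of the simple random walk is trivial for one of them and non-trivial for the other. Thus for solvable groups triviality of the boundary has no characterisation in terms of the group alone. The group is a semi-direct product of an elementary Abelian $3$-group and the two-dimensional lamplighter group. We also prove that the derived length is optimal: if a finitely generated group has a nilpotent normal subgroup with virtually nilpotent quotient, then triviality of the boundary does not depend on the choice of a symmetric finitely supported generating measure.
\end{abstract}

\maketitle

\section{Introduction}

Solvable groups are the classical testing ground for the question of when the Poisson boundary is trivial. Call a probability measure on a group \emph{admissible} if it is symmetric and its support is a finite generating set. Call it \emph{Liouville} if its Poisson boundary is trivial. Admissible measures are always Liouville on groups of subexponential growth \cite{Av}, and never on non-amenable groups \cite{Fu}. Among solvable groups of exponential growth both behaviours occur: Kaimanovich and Vershik \cite{KV} showed that admissible measures on the lamplighter group $\Z^d\wr\Z/2\Z$ are Liouville exactly when $d\le2$.

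In these examples the answer depends only on the group. The \emph{Stability Problem} asks whether this is always so. It dates from the early 1980s; see \cite{EF} for its history and \cite{FF,Go} for recent work around it. The analogous statement for quasi-isometric graphs is false, by examples of T.~Lyons \cite{Ly} and Benjamini \cite{Be}. Benjamini and Revelle \cite{BR} showed that the Green function of a lamplighter group is not stable under a change of measure. Forghani and Frisch \cite{FF} showed that a convex combination of Liouville measures of infinite support need not be Liouville.

For solvable groups, the problem has been approached through criteria which involve only the group. Erschler and Frisch \cite{EF} characterised the Liouville property for linear groups of positive characteristic, and deduced stability for them. Erschler, Frisch and Rychnovsky \cite{EFR} reduced the characteristic $0$ case to a conjecture on divisibility of polynomials. Gournay \cite{Go} gave a sufficient condition in terms of recurrence of centralisers. Both \cite{EF} and \cite{EFR} point out that for general solvable groups no characterisation has even been conjectured.

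We show that no such characterisation exists.

\begin{namedthm*}{Theorem A}
There is a solvable group $G$ of derived length $3$, with a symmetric generating set $S=\{x^{\pm1},y^{\pm1},b,\delta^{\pm1}\}$, such that
\begin{itemize}
\item the simple random walk for $S$ has non-trivial Poisson boundary;
\item the simple random walk for $S\cup\{(x\delta)^{\pm1}\}$ has trivial Poisson boundary.
\end{itemize}
Moreover, a symmetric measure $\mu$ with support $S$ is Liouville if and only if $\mu(x)>\mu(y)$.
\end{namedthm*}

The elements $x,y,b$ generate the lamplighter group $Q=\Z^2\wr\Z/2\Z$, and $G=M\rtimes Q$, where $M$ is an elementary Abelian $3$-group generated by the conjugates of $\delta$ (Definition \ref{def:group}). An admissible measure is Liouville exactly when its rate of escape is zero \cite{Va}. So positivity of the rate of escape on a solvable group also depends on the generating set.

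Our second result shows that this cannot happen with one layer fewer.

\begin{namedthm*}{Theorem B}
Let $G$ be a finitely generated group with a nilpotent normal subgroup $N$ such that $G/N$ is virtually nilpotent. If one admissible measure on $G$ is Liouville, then all of them are.
\end{namedthm*}

This class contains the metabelian groups and the amenable linear groups. The proof compares two measures directly, and does not decide which of these groups are Liouville. Together, the two theorems give the exact threshold.

\begin{namedthm*}{Corollary C}
The Stability Problem has a positive answer in the class of solvable groups of derived length at most $d$ if and only if $d\le2$. The same holds with Fitting length in place of derived length.
\end{namedthm*}

We explain the idea of Theorem A. The boundary of $M\rtimes Q$ is non-trivial exactly when the conjugates of $\delta$ along a trajectory in $Q$ span a space of linearly growing dimension. We build $M$ from tensor products over many scales. At each scale there are barriers containing traps. Two pieces of trajectory on opposite sides of a barrier span overlapping subspaces if the barrier was crossed without touching a trap, and almost always transverse subspaces otherwise. The traps are small spots on a long thin cylinder. The probability of avoiding them is about $\exp(-\lambda\alpha^{1/4})$, where $\alpha=\mu(y)/\mu(x)$ and $\lambda$ is large. A small change of $\alpha$ therefore changes the loss of dimension per scale by an unbounded factor. We choose the number of scales so that the total loss is negligible for $\alpha\ge1$ and almost complete for $\alpha<1$.

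Several ingredients have precedents. Lemma \ref{lem:entropy} is a variant of the $\Delta$-restriction entropy estimates and of the comparison criterion of \cite{EF}. Exponential sensitivity of hitting probabilities also drives the examples of \cite{Ly,BR}. Subshifts were used to produce Liouville groups by Matte Bon \cite{MB}, and ours is built by filling periodic holes, as for Toeplitz subshifts. That small obstacles act as a killing rate is classical \cite{RT}.

Our group is a limit of an infinite sequence of quotients, which leaves the following open.

\begin{question}
Is the Liouville property stable for finitely presented solvable groups?
\end{question}

\section{Preliminaries}

\subsection{Notation and the groups $G_\Omega$}

Let $k$ be the field with three elements, so that $k^\times=\{\pm1\}$. For finite sets $Y\subset X$ we identify $k^Y$ with the functions on $X$ supported in $Y$.

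A \emph{scenery} is a function $\omega:\Z^2\to\{\pm1\}$. Sceneries are multiplied pointwise and translated by $\tau_z\omega=\omega(\cdot+z)$. For $\Lambda\subset\Z^2$, let $\cS(\Lambda)$ be the group of sceneries equal to $1$ outside $\Lambda$. A \emph{subshift} is a non-empty closed translation invariant set of sceneries. For a finite set $\Phi\subset\Z^2$ put
$$\chi_\Phi(\omega)=\prod_{z\in\Phi}\omega(z)\in k .$$
The functions $\chi_\Phi$, $\Phi\subset\Lambda$, are distinct characters of $\cS(\Lambda)$, so they are linearly independent on it.

The group $Q=\Z^2\wr\Z/2\Z$ consists of pairs $(\Phi,z)$, where $\Phi$ is the finite set of lit lamps and $z\in\Z^2$. We write $x,y$ for the horizontal and vertical unit translations, and $b=(\{0\},0)$.

\begin{definition}\label{def:group}
For a subshift $\Omega$, let $M_\Omega$ be the $k$-span of the functions $\chi_\Phi$ on $\Omega$. The group $Q$ acts on it by $((\Phi,z)f)(\omega)=\chi_\Phi(\omega)f(\tau_z\omega)$. We put $G_\Omega=M_\Omega\rtimes Q$, and denote by $\delta\in M_\Omega$ the constant function $1$.
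\end{definition}

Since $(\Phi,z)\delta=\chi_\Phi$, the elements $x,y,b,\delta$ generate $G_\Omega$. Its derived length is at most $3$.

\subsection{Random walks, boundary and entropy}

A measure is Liouville if and only if its bounded harmonic functions are constant. We write $H$ for Shannon entropy.

\begin{namedthm*}{Entropy criterion}[\cite{KV,De}]
A finitely supported measure $\mu$ is Liouville if and only if $H(\mu^{*n})=o(n)$.
\end{namedthm*}

The Liouville property passes to quotients. It is not affected by adding an atom at the identity, or by passing to a convolution power.

Let $\cN$ be the set of symmetric probability measures on $Q$ with support $\{1,x^{\pm1},y^{\pm1},b\}$. They are all Liouville \cite{KV}. For $\nu\in\cN$ put
$$\alpha=\alpha(\nu)=\nu(y)/\nu(x),$$
and let $(\Phi_t,Z_t)$ be the random walk. The measure $\nu$ dominates a multiple of the uniform measure on $\{1,b\}$. So we can sample the walk in such a way that at each time, with probability $\min(\nu(1),\nu(b))$, the current lamp is \emph{refreshed}: it is switched or not according to an independent fair coin.

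We use the following standard facts about the planar walk $Z_t$ (see \cite{LL}). They hold uniformly on compact subsets of $\cN$. The walk is recurrent. An excursion from the origin lasts longer than $r$, or reaches distance $r$, with probability $O(1/\log r)$. It visits any given point within distance $r$ with probability at least $c/\log r$.

\section{Linear independence along trajectories and estimates of entropy}

\subsection{Entropy of an Abelian normal subgroup}\label{sec:F}

Let $M$ be an Abelian normal subgroup of $G$, written additively. Let $\Gamma$ be a quotient of $G$ by a normal subgroup which contains $M$ and centralises $M$, so that $\Gamma$ acts on $M$. Let $\zeta$ be a symmetric finitely supported probability measure on $M$ with $\zeta(0)>0$. For a finite multiset $\cT$ in $\Gamma$, let $\zeta_\cT$ be the convolution of the measures $q\zeta$, $q\in\cT$. Writing $+$ for the union of multisets, put
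$$F(\cT)=H(\zeta_\cT),\qquad D_qF(\cT)=F(\cT+q)-F(\cT).$$
The function $F$ is invariant under left translations. If $m\sim\zeta$ and $f\sim\zeta_\cT$ are independent, then $D_qF(\cT)$ is the mutual information between $m$ and $qm+f$. So it lies in $[0,H(\zeta)]$, and it does not increase when $\cT$ grows.

Let $\nu$ be an admissible measure on $\Gamma$ and let $0<\theta<1$. Consider the walk which at each step marks its current position with probability $\theta$, and otherwise moves according to $\nu$. Let $\cT_n$ be the multiset of marks made in the first $n$ steps, and put
$$h_\zeta(\nu,\theta)=\lim_{n\to\infty}\E D_1F(\cT_n).$$

\begin{lemma}\label{lem:entropy}
Let $\mu=(1-\theta)\mu_0+\theta\zeta$, where $\mu_0$ is an admissible measure on $G$ projecting to $\nu$.
\begin{enumerate}
\item We have $\E F(\cT_n)/n\to\theta h_\zeta(\nu,\theta)$. If this limit is positive, then $\mu$ is not Liouville.
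\item If it is zero, then bounded $\mu$-harmonic functions are constant on the cosets of the normal subgroup generated by the support of $\zeta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Conditioning on the first step gives $\E F(\cT_{n+1})-\E F(\cT_n)=\theta\,\E D_1F(\cT_n)$. Sample the $\mu$-walk so that the marks correspond to the increments drawn from $\zeta$. Given the times of the marks and all other increments, the position at time $n$ is $fg$, where $g$ is fixed and $f\sim\zeta_{\cT_n}$. Hence $H(\mu^{*n})\ge\E F(\cT_n)$, which proves (1).

Suppose that the limit is zero, and let $q\in\Gamma$. With positive probability the walk begins with a fixed sequence of moves whose product is $q^{-1}$. Therefore $\E D_qF(\cT_n)=\E D_1F(q^{-1}\cT_n)\to0$. By Pinsker's inequality, for $m$ in the support of $\zeta$, the expected total variation distance between $\zeta_{\cT_n}$ and its translate by $qm$ tends to $0$. Thus $\|g\mu^{*n}-\mu^{*n}\|\to0$ for $g=qm$. The elements $g$ with this property form a subgroup, and bounded harmonic functions are invariant under right multiplication by them.
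\end{proof}

\subsection{The rank rate of a subshift}

Let $\Omega$ be a subshift and $\nu\in\cN$. Write $\chi_t=\chi_{\Phi_t}$, and let $V_{[s,t)}\subset M_\Omega$ be the span of the $\chi_u$ with $s\le u<t$.

\begin{definition}
The \emph{rank rate} of $\Omega$ is $\varrho_\nu(\Omega)=\Pb(\chi_0\notin V_{[1,\infty)})$.
\end{definition}

Count the vectors which are not in the span of the later ones. Since the increments are stationary, this gives
\begin{align}
\varrho_\nu(\Omega)&=\lim_t\frac1t\E\dim V_{[0,t)}=\inf_t\frac1t\E\dim V_{[0,t)},\label{eq:rate1}\\
t\varrho_\nu(\Omega)&=\E\dim V_{[0,t)}-\E\dim\big(V_{[0,t)}\cap V_{[t,\infty)}\big).\label{eq:rate2}
\end{align}
In particular $\varrho_\nu(\Omega')\le\varrho_\nu(\Omega)$ when $\Omega'\subset\Omega$.

\begin{lemma}\label{lem:criterion}
Let $\mu$ be an admissible measure on $G_\Omega$ which charges $1$ and $\delta$ and projects to $\nu\in\cN$. Then $\mu$ is Liouville if and only if $\varrho_\nu(\Omega)=0$.
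\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:entropy} with $\Gamma=Q$, with $\zeta$ uniform on $k\delta$, and with $\theta$ small. Then $F(\cT_n)/\log3$ is the dimension of the span of those $\chi_t$, $t<n$, for which the next step is a mark. This is at most $\dim V_{[0,n)}$. Its expectation is at least $n\theta\varrho_\nu(\Omega)$, because a mark is independent of the later increments. So $h_\zeta$ and $\varrho_\nu(\Omega)$ vanish together. When they vanish, bounded harmonic functions descend to $Q$, where they are constant.
\end{proof}

\begin{lemma}\label{lem:lamps}
Let $\cC\subset\cN$ be compact and let $\Lambda$ be a finite index subgroup of $\Z^2$.
\begin{enumerate}
\item Let $\nu\in\cC$, and start the walk at any point. The probability that all lamps of $\Lambda$ are off at some time after $u$ distinct points of $\Lambda$ have been visited is at most $Ce^{-cu}$. Here $C,c>0$ depend only on $\cC$.
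\item If $\Omega$ contains a coset of $\cS(\Lambda)$, then $\inf_{\nu\in\cC}\varrho_\nu(\Omega)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
List the visits to $\Lambda$, deleting consecutive repetitions. This gives a random walk $Y_1,Y_2,\dots$ with symmetric non-zero increments. By the Littlewood--Offord inequality \cite{Er}, a sum of $s$ increments takes any given value with probability at most $s^{-1/2}$. So after $4j^2$ steps this walk is outside any given set of $j$ points with probability at least $1/2$. Hence the expected number of indices $i$ with $|\{Y_1,\dots,Y_i\}|=j$ is at most $8j^2$.

Condition on the sequence of moves in $\Z^2$, and take such an index $i$. On arrival at $Y_i$, the lamps at the other $j-1$ visited points are independent, and each is lit with probability at least $c$. They do not change before the arrival at $Y_{i+1}$. So the probability in (1) is at most $\sum_{j\ge u}8j^2(1-c)^{j-1}$.

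By (1) there is $t$ such that, for all $\nu\in\cC$, with probability at least $1/2$ we have $\Phi_s\cap\Lambda\ne\emptyset$ for all $s\ge t$. On this event $\chi_0\notin V_{[t,\infty)}$, by independence of characters. Now \eqref{eq:rate2} gives $\varrho_\nu(\Omega)\ge1/(2t)$.
\end{proof}

\subsection{Sums of random subspaces}

All spaces in this subsection are finite dimensional. The first lemma uses the standard maximal subobject argument for supermodular functions.

\begin{lemma}\label{lem:average}
Let a finite group $K$ act linearly on $U$. Let $V\subset U$ be a subspace such that $\dim(V\cap U')\le\kappa\dim U'$ for every invariant subspace $U'$. Then for every subspace $W$, and for $h$ uniform in $K$,
$$\E\dim(V\cap hW)\le\kappa\dim W.$$
If $U$ is irreducible, one can take $\kappa=\dim V/\dim U$.
\end{lemma}

\begin{proof}
The function $f(W)=\E\dim(V\cap hW)-\kappa\dim W$ is $K$-invariant and satisfies $f(W+W')+f(W\cap W')\ge f(W)+f(W')$. So a sum of maximisers of $f$ is a maximiser. The largest maximiser is invariant, and hence $\max f\le0$.
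\end{proof}

Suppose that a group of functions $X\to\{\pm1\}$ separates the points of $X$. Then it spans the algebra $k^X$, and its invariant subspaces are the spaces $k^Y$. Together with a transitive group of permutations of $X$, it acts irreducibly. This gives a form of the uncertainty principle.

\begin{lemma}\label{lem:uncertainty}
Let $V$ be spanned by at most $N$ characters of the group $X=\{\pm1\}^m$. Then $\dim(V\cap k^Y)\le N|Y|/|X|$ for all $Y\subset X$.
\end{lemma}

\begin{proof}
Let $K$ be generated by the translations and the multiplications by characters. The former preserve $V$ and the latter preserve $k^Y$. So $\dim(V\cap hk^Y)$ does not depend on $h\in K$, and Lemma \ref{lem:average} applies.
\end{proof}

Call a random subspace \emph{balanced} if its law is invariant under a finite irreducible group. The \emph{deficiency} of a list of subspaces is
$$\df(V_1,\dots,V_m)=\sum_i\dim V_i-\dim\sum_iV_i=\sum_i\dim\Big(V_i\cap\sum_{j>i}V_j\Big).$$

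\begin{lemma}\label{lem:deficiency}
Let $V_1,\dots,V_m\subset U$ be independent balanced subspaces with $\dim V_i\le v_i\dim U$, and put $v=\sum v_i$.
\begin{enumerate}
\item $\E\df(V_1,\dots,V_m)\le v^2\dim U$.
\item Let $e_1,\dots,e_m$ be uniform in $\{\pm1\}^n\subset k^n$, independent of each other and of the $V_i$. Then
$$\E\df(V_1\otimes e_1,\dots,V_m\otimes e_m)\le(2^{1-n}v^2+v^3)\dim U.$$
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:average}, $\E\dim(V_i\cap W)\le v_i\E\dim W$ whenever $W$ is independent of $V_i$. This proves (1).

The deficiency in (2) is $\sum_i\dim(V_i\cap W_i)$, where $W_i=\{u:u\otimes e_i\in\sum_{j>i}V_j\otimes e_j\}$ is independent of $V_i$. Let $A$ be the set of $j>i$ with $e_j\ne\pm e_i$. Reduce $\sum_{j>i}V_j\otimes e_j$ modulo $U\otimes e_i$. The kernel is $W_i\otimes e_i$. The image has dimension at least $\dim\sum_{j\in A}V_j$, because independent vectors of $U$ stay independent when tensored with non-zero vectors. Therefore
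$$\dim W_i\le\sum_{j>i,\ j\notin A}\dim V_j+\df(V_j:j\in A).$$
By (1), $\E\dim W_i\le(2^{1-n}v+v^2)\dim U$, and (2) follows.
\end{proof}

\section{A finite model sensitive to the parameter $\alpha$}\label{sec:model}

Fix $0<\eta<1/4$ and let $\eta\le\alpha\le1/\eta$. In this section the constants $C,c>0$ depend only on $\eta$. Let $\lambda$ be an integer, large in terms of $\eta$, and put
$$n=2\lambda,\qquad n_0=\lceil e^\lambda\rceil,\qquad J=\lceil e^{(2-\eta)\lambda}\rceil.$$

\subsection{Definition of the model}

A \emph{cell} of level $0$, or \emph{leaf}, is a pair of consecutive integers. A cell $I$ of level $j\ge1$ is an interval consisting of a cell $I^0$ of level $j-1$, then $\lambda^{j+1}$ sites called the \emph{gap} of $I$, and then a cell $I^1$ of level $j-1$. It has at most $2\lambda^{j+1}$ sites, of which $2^{j+1}$ belong to leaves.

Form a cycle $\Z/P\Z$ from the site $0$, then $\lambda^{J+2}$ \emph{empty} sites, then one cell of level $J$ called the \emph{root}, and then $\lambda^{J+2}$ more empty sites. So $P\le3\lambda^{J+2}$. From now on, cells are the cells of the root. Put $T=\lambda P^2$.

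Attach to each leaf $I$ the space $A_I=k^{n_0}$, and to each other cell the space $A_I=k^n$. Let $A_\infty=k^{\lambda Tn_0n^J}$. Put $U_I=\bigotimes_{I'\subset I}A_{I'}$, write $U_*$ for this space when $I$ is the root, and put
\begin{equation}\label{eq:d}
U=U_*\otimes A_\infty,\qquad d=\frac{\dim U}{n_0n^J}=\lambda T\dim U_* .
\end{equation}
In each factor of $U$, the vectors with coordinates $\pm1$ form a group under coordinatewise multiplication. Let $B$ be the product of these groups. An element $g=(g_I)\in B$ defines a vector $\bigotimes g_I\in U$, which we also denote by $g$.

To each site $a$ we attach a subgroup $B_a$, which is a product of some of the factors of $B$, and a probability $p_a$.
\begin{itemize}
\item If $a$ is in a leaf, $B_a$ consists of all factors except those of the cells containing $a$, and $p_a=1$.
\item If $a$ is in the gap of a cell $I$ of level $j$, then $B_a$ consists of the factors of the cells $I'\subset I$, including $I$. We put $m_a=2\lambda^{2j}$ and $p_a=\sqrt\alpha/(\sqrt\alpha+m_a)$.
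\item $B_0$ consists of the factors of all cells, $m_0=1$ and $p_0=\sqrt\alpha/(\sqrt\alpha+m_0)$.
\item If $a$ is empty, $B_a$ is trivial and $p_a=0$.
\end{itemize}

The model is a Markov chain $(a_s,g_s)$, where $a_s$ is the simple random walk on the cycle. The step $s$ is \emph{active} with probability $p_{a_s}$. If it is active, $g_s^{-1}g_{s+1}$ is uniform in $B_{a_s}$; otherwise $g_{s+1}=g_s$. All choices are independent. The path $(a_s)$ together with the set of active steps is the \emph{itinerary}.

If $a_s$ is in a leaf, we call $s$ a \emph{leaf step}, and let $E_s\subset U$ be the span of the coset $g_sB_{a_s}$. Thus $E_s$ is the tensor product of the lines $kg_{s,I}$, for the cells $I\ni a_s$, and of all the remaining factors of $U$. Its dimension is $d$.

An active step $s$ \emph{resets} the cell $I$ if $B_{a_s}$ contains the factor of $I$. It then resets all cells inside $I$. An \emph{$I$-block} is a maximal non-empty set of leaf steps in $I$ which are not separated by a reset of $I$. When $I$ is a leaf or the root, we speak of leaf-blocks and root-blocks.

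\begin{proposition}\label{prop:model}
\begin{enumerate}
\item Let $\alpha\ge1$, and let $a_0$ be a uniformly chosen site of a leaf. Let $W$ be the sum of the $E_s$ over the leaf steps $0<s\le T$ outside the leaf-block of step $0$. Then
$$\E\dim(E_0\cap W)\le C\lambda^3e^{-\eta\lambda/2}d.$$
\item Let $\alpha^{1/4}\le1-2\eta$. Run the chain for $T'$ steps from any state. If $T'$ is large enough in terms of $\lambda$ and $\eta$, then
$$\E\sum_{\text{\rm root-blocks }\beta}\dim\sum_{s\in\beta}E_s\le Ce^{-\eta\lambda/2}\,d\,2^JT'/P.$$
\end{enumerate}
\end{proposition}

Multiplication by an element of $B$ preserves dimensions, so $g_0$ plays no role. In the proof we work with the stationary chain indexed by $\Z$.

\subsection{The Green function of a cell}

Let $I$ have level $j\ge1$. For sites $a,a'$ in leaves of $I$, let $\cG_I(a,a')$ be the expected number of visits to $a'$, starting from $a$, before the first reset of $I$.

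\begin{lemma}\label{lem:green}
We have $\cG_I\le C\lambda^j$. If $j<J$, and one of $a,a'$ is in $I^0$ and the other in $I^1$, then
$$c\lambda^je^{-\alpha^{1/4}\lambda}\le\cG_I(a,a')\le C\lambda^je^{-\alpha^{1/4}\lambda}.$$
\end{lemma}

\begin{proof}
We regard a reset of $I$ as killing the walk. In terms of networks \cite{LP}, each site of the gap of $I$ is joined to the ground by a conductance $\sqrt\alpha\lambda^{-2j}$. Send a unit flow from $a'$ to the gap, and drain it in equal parts through the first $\lambda^j$ sites of the gap. Its energy is at most $C\lambda^j$. Hence $\cG_I(a,a')\le\cG_I(a',a')\le C\lambda^j$.

Now let $j<J$ and, say, $a\in I^0$, $a'\in I^1$. Define $\gamma>0$ by $\cosh\gamma=1+\frac12\sqrt\alpha\lambda^{-2j}$. Then $\gamma\lambda^{j+1}=\alpha^{1/4}\lambda+O(1)$, and the functions $i\mapsto e^{\pm\gamma i}$ are harmonic for the killed walk in the gap.

Leaves outside $I$ kill the walk, so to reach $a'$ it must cross the gap. Number the sites of the gap from $1$. The function equal to $\cosh(\gamma(i-\frac12))$ for $i\ge0$, and constant for $i\le0$, is superharmonic up to the right end of the gap. So the gap is crossed with probability at most $2e^{-\gamma\lambda^{j+1}}$. This gives the upper bound.

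Let $(A,A')$ be the interval obtained by extending $I$ by $\lambda^{j+1}$ on both sides. The killing probability at each of its sites is at most that in the gap of $I$. Compare with the walk which has the latter killing probability everywhere and is also killed at $A$ and $A'$. We obtain
$$\cG_I(a,a')\ge\frac{2\cosh\gamma\,\sinh(\gamma(a-A))\,\sinh(\gamma(A'-a'))}{\sinh\gamma\,\sinh(\gamma(A'-A))}\ge\frac c\gamma e^{-\gamma(a'-a)}.$$
It remains to note that $a'-a\le\lambda^{j+1}+4\lambda^j$.
\end{proof}

For a quantity $f$ attached to $I$-blocks, put $\langle f\rangle_I=P\,\E\sum_{\beta:\min\beta=0}f(\beta)$. This is the mean amount of $f$ per $P$ steps, that is, per visit to a given site. By stationarity, it can be computed by distributing $f(\beta)$ among the steps of $\beta$ in any shift invariant way.

For an $I$-block $\beta$, let $\beta^i$ be the set of its steps in $I^i$. Counting pairs and triples of steps with the Markov property and Lemma \ref{lem:green}, we get
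\begin{equation}\label{eq:moments}
\langle|\beta|\rangle_I=2^{j+1},\qquad\langle|\beta|^2\rangle_I\le C2^jn^j,\qquad\langle|\beta|^3\rangle_I\le C2^jn^{2j},
\end{equation}
and, for $j<J$,
\begin{equation}\label{eq:cross}
\langle|\beta^0||\beta^1|\rangle_I\le C2^jn^je^{-\alpha^{1/4}\lambda}.
\end{equation}

\subsection{The loss of dimension in a block}

For a set $\beta$ of leaf steps put $w(\beta)=d^{-1}\dim\sum_{s\in\beta}E_s\le|\beta|$. A leaf-block has $w=1$.

Let $I$ have level $j\ge1$, let $\beta$ be an $I$-block, and put $\vartheta_j=n_0^{-1}n^{1-j}$. The vectors $g_{s,I'}$ with $I'\supset I$ are constant on $\beta$. So $\sum_{s\in\beta}E_s$ is the tensor product of their lines, of the other factors not belonging to $U_I$, and of a subspace
$$V_\beta\subset U_{I^0}\otimes U_{I^1}\quad\text{of relative dimension }\vartheta_jw(\beta).$$
This subspace has the form $V^0\otimes U_{I^1}+U_{I^0}\otimes V^1$, where the summands come from $\beta^0$ and $\beta^1$. They meet in $V^0\otimes V^1$, so
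\begin{equation}\label{eq:tensor}
w(\beta)=w(\beta^0)+w(\beta^1)-\vartheta_jw(\beta^0)w(\beta^1).
\end{equation}
The set $\beta^i$ is a union of $I^i$-blocks. Let $X^i$ be the sum of $w$ over these blocks, and put $\loss(\beta)=X^0+X^1-w(\beta)\ge0$. Then
\begin{equation}\label{eq:recursion}
\langle w\rangle_I=\langle w\rangle_{I^0}+\langle w\rangle_{I^1}-\langle\loss\rangle_I .
\end{equation}

\begin{lemma}\label{lem:loss}
\begin{enumerate}
\item Let $\alpha\ge1$. Then $2^{-j}\langle\loss\rangle_I$ is at most $C\lambda^4e^{-2\lambda}$ for $1<j<J$, and at most $C\lambda^4e^{-\lambda}$ for $j=1$ and $j=J$.
\item For $1\le j<J$,
$$\langle\loss\rangle_I\ge c\,\vartheta_j\lambda^je^{-\alpha^{1/4}\lambda}\langle w\rangle_{I^0}\langle w\rangle_{I^1}-C2^j\lambda^2e^{-2\lambda}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Condition on the itinerary. For each cell $I'$, each $I'$-block carries one value of $g_{s,I'}$. All these vectors are independent and uniform. Consequently, for distinct $I^i$-blocks $\beta'$, the subspaces $V_{\beta'}$ and the vectors $g_{s,I^i}$ are all independent. Each $V_{\beta'}$ is balanced, since its law is invariant under signed permutations of the coordinates in each tensor factor.

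For $j\ge2$ we apply Lemma \ref{lem:deficiency}(2) with $v\le\vartheta_{j-1}|\beta|$. It bounds the conditional expectation of $X^i-w(\beta^i)$ by
$$2^{1-n}\vartheta_{j-1}|\beta|^2+\vartheta_{j-1}^2|\beta|^3.$$
For $j=1$, Lemma \ref{lem:deficiency}(1), applied to lines in $k^{n_0}$, gives the bound $|\beta|^2/n_0$. By \eqref{eq:tensor}, the rest of the loss is at most $\vartheta_j|\beta^0||\beta^1|$. For $1<j<J$, \eqref{eq:moments} and \eqref{eq:cross} now give
$$2^{-j}\langle\loss\rangle_I\le C\Big(\frac{4^{-\lambda}n^2}{n_0}+\frac{n^4}{n_0^2}+\frac{ne^{-\lambda}}{n_0}\Big)\le C\lambda^4e^{-2\lambda}.$$
For $j=1$ and $j=J$ we use \eqref{eq:moments} alone.

(2) We first check that
\begin{equation}\label{eq:losslower}
\loss(\beta)\ge\vartheta_jX^0X^1-\vartheta_j^2|\beta|^3 .
\end{equation}
Since $X^i\le|\beta|$, the right side is negative if $\vartheta_j|\beta|>1$. Otherwise, $\vartheta_jX^0X^1-\vartheta_jw(\beta^0)w(\beta^1)\le\sum_i(X^i-w(\beta^i))$, and \eqref{eq:tensor} gives $\loss(\beta)\ge\vartheta_jX^0X^1$.

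For a leaf step $s$ in $I^0$, let $d\Delta^-(s)$ be the dimension of $E_s$ modulo the spaces of the earlier steps of its $I^0$-block. For a leaf step $t$ in $I^1$, let $d\Delta^+(t)$ be the dimension of $E_t$ modulo the spaces of the later steps of its $I^1$-block. Then $X^0=\sum_{s\in\beta^0}\Delta^-(s)$ and $X^1=\sum_{t\in\beta^1}\Delta^+(t)$.

Let $s<t$. Given $a_s$ and $a_t$, the variable $\Delta^-(s)$, the event that $I$ is not reset between $s$ and $t$, and the variable $\Delta^+(t)$ are independent. Put $\varphi^\pm(a)=\E[\Delta^\pm(0)\mid a_0=a]$. Summing over the sites in leaves of $I^0$ and $I^1$, we get
$$\langle X^0X^1\rangle_I\ge\sum_{a,a'}\varphi^-(a)\,\cG_I(a,a')\,\varphi^+(a')\ge c\lambda^je^{-\alpha^{1/4}\lambda}\langle w\rangle_{I^0}\langle w\rangle_{I^1}.$$
Now combine this with \eqref{eq:losslower} and \eqref{eq:moments}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:model}]
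(1) Let $m=2^{J+1}T/P$ be the expected number of leaf steps in $[0,T)$. Then $e^\lambda\le m\le6\lambda^3n^J$. Since $T\ge P^2$, the expected number of leaf steps in $[0,2T)$ is at most $Cm$ from any starting site. So the second moment of this number is at most $Cm^2$.

Each leaf-block $\beta$ has a single space $E_\beta$. List in order of time the leaf-blocks which meet $[0,2T)$, and let $d\mathcal D$ be the deficiency of their spaces. We claim that
\begin{equation}\label{eq:total}
\E\mathcal D\le C\lambda^4e^{-\eta\lambda}m.
\end{equation}
At most one of these blocks starts before time $0$. Removing it changes $\mathcal D$ by at most $1$. Group the others according to their root-blocks. The deficiency is the sum of the deficiencies inside the groups, plus the deficiency of the list of the sums of the groups.

The first part is at most the sum, over leaf-blocks $\beta$ starting in $[0,2T)$, of the dimension of the intersection of $E_\beta$ with the sum of all later spaces in its root-block. Over an entire root-block these dimensions add up to $d$ times the total loss at all levels. There are $2^{J-j}$ cells of level $j$. So by Lemma \ref{lem:loss}(1) the first part contributes to $\E\mathcal D$ at most
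$$\frac{2T}P\sum_I\langle\loss\rangle_I\le Cm\lambda^4\big(Je^{-2\lambda}+e^{-\lambda}\big).$$
Given the itinerary, the sums of the groups have the form $V\otimes A_\infty$ with independent balanced subspaces $V\subset U_*$. By Lemma \ref{lem:deficiency}(1), the second part contributes at most $Cm^2/(n_0n^J)\le C\lambda^3e^{-\lambda}m$. This proves \eqref{eq:total}.

For $\beta$ in our list, let $df_\beta$ be the dimension of the intersection of $E_\beta$ with the sum of the later spaces in the list. Then $0\le f_\beta\le1$ and $\sum f_\beta=\mathcal D$. A leaf-block lies in a block of level $1$, so Lemma \ref{lem:green} gives $\E\sum_\beta|\beta\cap[0,T)|^2\le C\lambda m$. By stationarity and the Cauchy--Schwarz inequality, the expectation in (1) is at most
$$\frac dm\,\E\sum_\beta|\beta\cap[0,T)|\,f_\beta\le\frac dm\,(C\lambda m)^{1/2}(\E\mathcal D)^{1/2}\le C\lambda^3e^{-\eta\lambda/2}d.$$

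(2) Let $r_j$ be the maximum of $2^{-j}\langle w\rangle_I$ over the cells of level $j$. By \eqref{eq:recursion}, $2\ge r_0\ge r_1\ge\dots\ge r_J$. Put $q=ce^{-(2-2\eta)\lambda}$ with $c$ small. The function $(u+v)/2-quv$ is increasing in each variable on $[0,2]^2$. So \eqref{eq:recursion} and Lemma \ref{lem:loss}(2) give
$$r_j\le r_{j-1}-qr_{j-1}^2+C\lambda^2e^{-2\lambda}\qquad(1\le j<J).$$
Summing over $j$, we get $(J-1)qr_J^2\le2+CJ\lambda^2e^{-2\lambda}\le C$. Hence $r_J\le Ce^{-\eta\lambda/2}$.

The chain forgets its starting site in bounded expected time, and a truncated root-block contributes at most $\dim U$. So the expectation in (2) equals $d\,2^Jr_JT'/P$, up to an error bounded in terms of $\lambda$ and $\eta$.
\end{proof}

\section{Realisation of the model by sceneries. Proof of Theorem A}

\subsection{Reduction to an inductive step}

\begin{definition}
A subshift is \emph{of lattice type} if it is the union of the translates of $\cF\cdot\cS(\Lambda)$, where $\Lambda=R_1\Z\times R_2\Z$ with $R_1,R_2\ge1$, and $\cF$ is a finite set of sceneries with finite orbits.
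\end{definition}

\begin{proposition}\label{prop:step}
Let $\Omega$ be of lattice type, let $\cC\subset\cN$ be compact, and let $\eta,\varepsilon>0$. There is a subshift $\Omega'\subset\Omega$ of lattice type such that for all $\nu\in\cC$:
\begin{enumerate}
\item $\varrho_\nu(\Omega')\ge\varrho_\nu(\Omega)-\varepsilon$ if $\alpha(\nu)\ge1$;
\item $\varrho_\nu(\Omega')\le\varepsilon$ if $\alpha(\nu)^{1/4}\le1-2\eta$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem A, assuming Proposition \ref{prop:step}]
Choose compact sets $\cC_1\subset\cC_2\subset\cdots$ with union $\cN$, and positive numbers $\eta_i\to0$. Let $\Omega_0$ be the set of all sceneries. Obtain $\Omega_i$ from $\Omega_{i-1}$ by the proposition, applied with $\cC_i$, $\eta_i$ and
$$\varepsilon_i=4^{-i}\inf_{\nu\in\cC_i}\varrho_\nu(\Omega_{i-1}).$$
This number is positive by Lemma \ref{lem:lamps}. Put $\Omega=\bigcap\Omega_i$ and $G=G_\Omega$.

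If $\alpha(\nu)<1$, then $\varrho_\nu(\Omega)\le\varrho_\nu(\Omega_i)\le4^{-i}$ for large $i$, so $\varrho_\nu(\Omega)=0$.

If $\alpha(\nu)\ge1$, then $\varrho_\nu(\Omega_i)\ge(1-4^{-i})\varrho_\nu(\Omega_{i-1})$ for large $i$. So $\varrho=\lim\varrho_\nu(\Omega_i)$ is positive. The dimension of $V_{[0,t)}$ depends on the subshift only through its patterns in $[-t,t]^2$. By compactness, these are the same for $\Omega$ and for $\Omega_i$ when $i$ is large. Thus \eqref{eq:rate1} gives $\varrho_\nu(\Omega)\ge\varrho>0$.

Add an atom at the identity to each measure in the theorem, and apply Lemma \ref{lem:criterion}. The uniform measure on $S$ has $\alpha=1$, and the uniform measure on $S\cup\{(x\delta)^{\pm1}\}$ has $\alpha=1/2$. Finally, $G$ is not metabelian, by Theorem B.
\end{proof}

The rest of this section is the proof of Proposition \ref{prop:step}.

\subsection{Construction of $\Omega'$}

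We may assume that $\cF$ is invariant under translations by $\Lambda$. We may also decrease $\eta$, so that $\eta<1/4$ and $\eta\le\alpha\le1/\eta$ on $\cC$. Take the model of Section \ref{sec:model} with $\lambda$ large. Then let $\ell$ be a large multiple of $R_2$. Choose a multiple $L$ of $R_1$ and a multiple $D$ of $2\lambda^{2J}\ell$ such that, as $\ell\to\infty$,
\begin{equation}\label{eq:scales}
L\sim\frac{\ell\log\ell}\pi,\qquad D\sim\frac{\lambda^6L}{2^Jd}.
\end{equation}
Constants $C,c$ now depend on $\cC,\eta,\Lambda,\cF$, but not on $\lambda$. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $\ell\to\infty$ with $\lambda$ fixed. All estimates are uniform in $\nu\in\cC$.

Put $\Lambda'=PL\Z\times\ell\Z$ and $\Pi=PL\Z\times D\Z$, so that $\Pi\subset\Lambda'\subset\Lambda$. For $a\in\Z$, \emph{line $a$} is the vertical line $z_1=aL$. It corresponds to the site $a\bmod P$. We define a $\Pi$-periodic labelling $\mathsf h:\Z^2\to B$, trivial except at the following points of $\Lambda$.
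\begin{itemize}
\item Let $\{a,a+1\}$ be a leaf. In the \emph{leaf strip} $aL<z_1<(a+1)L$, the label of a point of $\Lambda$ depends only on $z_1$, and runs cyclically through all elements of $B_a$.
\item Let $a$ be a site of a gap, or $a\equiv0$. The points $(aL,im_a\ell)$, $i\in\Z$, are called \emph{traps}. The $|B_a|$ points of $\Lambda$ immediately above each trap are labelled by the elements of $B_a$.
\end{itemize}
The points of $\Lambda'$ are exactly the traps on the lines $a\equiv0$.

Using the standard tensor basis, write $U=k^\Xi$. Each $\xi\in\Xi$ gives a character $g\mapsto g(\xi)$ of $B$, and hence a scenery $\omega_\xi(z)=\mathsf h(z)(\xi)$. Let $\omega_*\in\cS(\Lambda)$ be a $\Pi$-periodic scenery, to be chosen in Lemma \ref{lem:scenery}. For $v\in\Z^2/\Pi$ put
$$\Sigma_v=\{\tau_v(\omega_*\omega_\xi\omega'):\xi\in\Xi,\ \omega'\in\cS(\Lambda')\}.$$
Let $z$ run through representatives of $\Z^2/\Lambda$, and let $\omega$ run through $\cF$. We have $\Omega=\bigcup_{z,\omega}\tau_z\omega\cdot\tau_z\cS(\Lambda)$, and we define
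\begin{equation}\label{eq:new}
\Omega'=\bigcup_{z,\omega}\ \bigcup_{v\in(z+\Lambda)/\Pi}\tau_z\omega\cdot\Sigma_v\subset\Omega.
\end{equation}
Since $\cF$ is $\Lambda$-invariant, this is the subshift of lattice type given by $\Lambda'$ and the sceneries $\omega\omega_*\omega_\xi$.

The factor $\tau_z\omega$ only multiplies each $\chi_t$ by a constant sign, which does not affect spans. On $\Sigma_v$, as a function of $(\xi,\omega')$, we have
\begin{equation}\label{eq:fibre}
\chi_t=\pm g(t)\otimes\chi_{\Psi_t},\qquad\text{where}\quad g(t)=\prod_{u\in\Phi_t+v}\mathsf h(u),\quad\Psi_t=(\Phi_t+v)\cap\Lambda'.
\end{equation}
So the restriction to $\Sigma_v$ is described by the walk started at $v$.

\subsection{Comparison with the finite model}

After its first visit to a line, the trajectory splits into \emph{passages}. A passage at $a$ starts on line $a$ and ends on reaching line $a\pm1$. We call it \emph{active} if $a$ is in a leaf or if it visits a trap. We define resets, blocks and the spaces $E_s$ for passages as for the steps of the model.

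During a passage at $a$, the element $g(t)$ stays in one coset of $B_a$. So in a leaf passage the vector $g(t)$ stays in $E_s$. In any other passage it stays in a subspace of dimension $\dim U_*$. The set $\Psi_t$ changes only during active passages at $a\equiv0$, and these reset the root.

Call a point \emph{good} if its second coordinate is at distance at least $\ell/\log\ell$ from $\ell\Z$.

\begin{lemma}\label{lem:passage}
Consider a passage at $a$.
\begin{enumerate}
\item From any starting point, it ends at a good point with probability $1-o(1)$.
\item Suppose that it starts at a good point, or that $a$ is in a leaf. Then the joint law of its direction, its activity and the increment of $g$ is within $o(1)$ of the law in the model.
\item For large $\ell$, the expected number of values taken by $\Psi_t$ during the passage is at most $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $L/\ell\to\infty$, the passage contains at least $\ell^2$ vertical moves with probability $1-o(1)$. Given their number, the vertical displacement then takes each value modulo $\ell$ with probability at most $C/\ell$.

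(2) If points with all labels in $B_a$ are refreshed, then, given everything but the fair coins, the increment of $g$ is uniform in $B_a$. By recurrence, once the walk is at a point of line $a$, it refreshes all points within a bounded distance before the passage ends, with probability $1-o(1)$. This settles the case of a leaf. The case of an empty site is trivial.

Suppose that line $a$ carries traps. The same remark shows that, up to an error $o(1)$, the increment is uniform if a trap is visited and trivial otherwise. By reflection in line $a$, the direction is symmetric and independent of the activity and the increment. It remains to find the probability of visiting a trap.

Put $\ell'=m_a\ell$. Consider the continuous time walk on $(-L,L)\times\Z/\ell'\Z$, with horizontal rates $1$ and vertical rates $\alpha$, killed at $\pm L$. Let $\mathsf g(u)$ be its Green function between $(0,0)$ and $(0,u)$, for $|u|\le\ell'/2$. The Fourier transform in the second coordinate gives
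$$\mathsf g(u)=\frac L{2\ell'}+\frac1{\ell'}\sum_{0\ne j\in\Z/\ell'\Z}\cos\frac{2\pi ju}{\ell'}\cdot\frac{\tanh(L\gamma_j)}{2\sinh\gamma_j},\qquad\cosh\gamma_j=1+\alpha\Big(1-\cos\frac{2\pi j}{\ell'}\Big).$$
For $1\le|j|\le\ell'/2$ we have $(2\sinh\gamma_j)^{-1}=\ell'/(4\pi\sqrt\alpha|j|)+O(1)$ and $\tanh(L\gamma_j)=1-O(e^{-|j|})$. By \eqref{eq:scales} it follows that
$$\mathsf g(u)=\frac{\log\ell}{2\pi m_a}+\frac1{2\pi\sqrt\alpha}\log\frac{\ell'}{1+|u|}+o(\log\ell).$$
For a good starting point the middle term is $o(\log\ell)$. So the probability of visiting a trap is
$$\frac{\mathsf g(u)}{\mathsf g(0)}=\frac{1/m_a}{1/m_a+1/\sqrt\alpha}+o(1)=p_a+o(1).$$

(3) Only $a\equiv0$ matters. The expected number of visits to $\Lambda'$ is at most $C\mathsf g(0)\le C\log\ell$. After each visit, the next visited point of $\Lambda'$ is a different one with probability at most $C/\log\ell$. Between two such changes, $\Psi_t$ takes at most two values.
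\end{proof}

Thus, from a starting point as in (2), any fixed number of passages can be coupled with steps of the model so that they agree with probability $1-o(1)$.

\subsection{The upper bound}

We prove Proposition \ref{prop:step}(2), for any choice of $\omega_*$. Fix $v$, and take $T'$ as in Proposition \ref{prop:model}(2). Divide the passages after the first one into batches of $T'$.

The set $\Psi_t$ is constant on a root-block. So by \eqref{eq:fibre}, the functions $\chi_t$ from one batch span on $\Sigma_v$ a space of dimension at most
$$\sum_{\text{root-blocks }\beta\text{ of the batch}}\dim\sum_{s\in\beta}E_s\ +\ \dim U_*\sum_{\text{passages}}\#\{\text{values of }\Psi_t\}.$$
The first term never exceeds $T'd$. By \eqref{eq:d}, $\dim U_*\le e^{-\lambda}d/P$. Hence by Lemma \ref{lem:passage} and Proposition \ref{prop:model}(2), for large $\ell$ the expected dimension is at most $Ce^{-\eta\lambda/2}d\,2^JT'/P$.

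The durations of the passages are independent and identically distributed, with mean at least $L^2$. So, with probability tending to $1$ as $t\to\infty$, at most $2t/(T'L^2)$ batches begin before time $t$. In any case $\dim V_{[0,t)}\le t$. The union \eqref{eq:new} has $|\cF|PLD$ terms. By \eqref{eq:rate1} and \eqref{eq:scales},
$$\varrho_\nu(\Omega')\le C\cdot PLD\cdot\frac{e^{-\eta\lambda/2}d\,2^J}{PL^2}\le C\lambda^6e^{-\eta\lambda/2}.$$
This is less than $\varepsilon$ for large $\lambda$.

\subsection{The lower bound}

Now let $\alpha\ge1$. Put $N=\lfloor L^{1/10}\rfloor$ and $N'=\lfloor\sqrt N\rfloor$. We will show that $V_{[0,N)}$ has the same dimension on $\Omega'$ as on $\Omega$, and is almost transverse to $V_{[N,\infty)}$.

Fix one of the representatives $z$. Let $\mathcal O$ be the set of $v\in(z+\Lambda)/\Pi$ lying in the middle third of a leaf strip. For $v\in\mathcal O$, with leaf $\{a,a+1\}$, let $E^v\subset U=k^\Xi$ be the span of $B_a$. It is the algebra of functions which do not depend on the coordinates $\xi_I$, $I\ni a$. Fixing these coordinates, we identify $E^v$ with the functions on a set $\Xi_v\subset\Xi$ of size $d$. Put
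$$X=\{(v,\xi):v\in\mathcal O,\ \xi\in\Xi_v\},\qquad\omega_p=\tau_v(\omega_*\omega_\xi)\in\tau_z\cS(\Lambda)\quad\text{for }p=(v,\xi).$$
By \eqref{eq:scales},
\begin{equation}\label{eq:X}
|X|=d\,|\mathcal O|\ge c\,d\,2^JLD\ge c\lambda^6L^2 .
\end{equation}

\begin{lemma}\label{lem:scenery}
For large $\ell$ one can choose $\omega_*$ such that the following holds for each representative $z$.
\begin{enumerate}
\item Take any trajectory, and any subspace $V'\ne0$ of the span of $\chi_0,\dots,\chi_{N-1}$ on $\tau_z\cS(\Lambda)$. The proportion of $p\in X$ such that $V'$ does not vanish identically at $\omega_p$ is at least $\dim V'/(2N)$.
\item For $p\ne p'$, the sceneries $\omega_p$ and $\omega_{p'}$ differ on every square of side $\lceil\log L\rceil$ contained in $[-2N,2N]^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the $O(L^2)$ values of $\omega_*$ on $\Lambda/\Pi$ independently and uniformly.

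(1) The restriction of $\omega_p$ to $(\Lambda-z)\cap[-N,N]^2$ is uniform. So by Lemma \ref{lem:uncertainty} the proportion has expectation at least $\dim V'/N$. Changing one value of $\omega_*$ changes the proportion by $O(N^2/L^2)$. By the bounded differences inequality \cite{Mc}, it falls $1/(2N)$ below its expectation with probability at most $\exp(-c'L^2/N^6)$, where $c'>0$ does not depend on $\ell$. There are at most $6^N$ trajectories, and at most $3^{N^2}$ subspaces for each. So (1) holds with probability $1-o(1)$.

(2) Let $p=(v,\xi)$ and $p'=(v',\xi')$. If $v=v'$, the square translated by $v$ lies in the leaf strip and contains all labels from $B_a$. These separate the points of $\Xi_v$. If $v\ne v'$, agreement on the square imposes at least $c\log^2L$ conditions of the form $\omega_*(u+v)=\pm\omega_*(u+v')$. At least a third of them involve disjoint pairs of points of $\Lambda/\Pi$. So agreement has probability at most $2^{-c\log^2L}$, while the number of choices of $p,p'$ and the square is polynomial in $L$.
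\end{proof}

Fix such an $\omega_*$. Consider the functions $\chi_t$ on the disjoint union of the $\Sigma_v$, $v\in\mathcal O$, parametrised as in \eqref{eq:fibre}. Let $V$ be their span for $t<N$, and $W$ their span for $t\ge N+N'$. Put
$$\cE=\bigoplus_{v\in\mathcal O}E^v\otimes1\cong k^X.$$
For $\Phi\subset[-2N,2N]^2$ the function $\chi_\Phi$ is a unit of the algebra $\cE$, corresponding to $p\mapsto\chi_\Phi(\omega_p)$. In particular $V\subset\cE$.

\begin{lemma}\label{lem:transverse}
$\E\dim(V\cap W)\le2N\,\E\dim(W\cap\cE)/|X|+o(N)$.
\end{lemma}

\begin{proof}
Let $\mathcal R$ be the set of points refreshed between times $N$ and $N+N'$. With probability $1-o(1)$, the walk completes $\lfloor\sqrt{\log L}\rfloor$ excursions from $Z_N$ during this time. Each excursion refreshes a given point within distance $2\log L$ with probability at least $c/\log\log L$. So, with probability $1-o(1)$, $\mathcal R$ contains a square of side $\lceil\log L\rceil$.

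Assume that this happens, and condition on everything except the fair coins used between these two times. Let $K=\{\chi_\Phi:\Phi\subset\mathcal R\}$. Then $V$ is fixed, and $W\cap\cE=hW_0$, where $W_0$ is fixed and $h$ is uniform in $K$. By Lemma \ref{lem:scenery}(2), $K$ separates the points of $X$, so its invariant subspaces are the spaces $k^Y$. By Lemma \ref{lem:scenery}(1), $\dim(V\cap k^Y)\le2N|Y|/|X|$. Now apply Lemma \ref{lem:average}.
\end{proof}

\begin{lemma}\label{lem:future}
$\E\dim(W\cap\cE)/|X|\le\epsilon(\lambda)+o(1)$, where $\epsilon(\lambda)\to0$ as $\lambda\to\infty$.
\end{lemma}

\begin{proof}
Let $W^v$ be the span on $\Sigma_v$ of the $\chi_t$ with $t\ge\lambda^5L^2$. Then
$$\dim(W\cap\cE)\le\lambda^5L^2+\sum_{v\in\mathcal O}\dim\big(W^v\cap(E^v\otimes1)\big).$$
By \eqref{eq:X}, the first term is at most $C|X|/\lambda$. By \eqref{eq:fibre} and independence of characters, only the times with $\Psi_t=\emptyset$ contribute to the intersections in the sum.

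Start the walk at a uniformly chosen $v\in\mathcal O$. Its first passage, which we number $0$, is at a site of the leaf of $v$, and $E_0=E^v$. The law of this site is at most twice the uniform law on the sites of leaves. Couple the passages $0,\dots,T$ with the model, using Lemma \ref{lem:passage}. We exclude two further events.

First, the walk may fail to reach a line of another leaf by time $\lambda^5L^2$. There is such a line within distance $2\lambda^2L$, so this has probability at most $C\lambda^{-1/2}+o(1)$.

Second, $\Psi_t$ may be empty at some time after passage $T$. Lift the walk $a_s$ to $\Z$. In $T=\lambda P^2$ steps, the number of distinct multiples of $P$ that it visits tends to infinity in probability as $\lambda\to\infty$. The first visits to them are active independently, with probability $p_0\ge c$. The corresponding active passages visit distinct points of $\Lambda'$. By Lemma \ref{lem:lamps}(1), this event has probability at most $\epsilon_1(\lambda)+o(1)$, where $\epsilon_1(\lambda)\to0$.

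Outside these events, every time $t\ge\lambda^5L^2$ with $\Psi_t=\emptyset$ belongs to a passage $s\le T$ after the first leaf-block. The passages which are not at leaves contribute a space of dimension at most $(T+1)\dim U_*\le2d/\lambda$. The others are covered by Proposition \ref{prop:model}(1). Hence the average over $v$ of $\E\dim(W^v\cap(E^v\otimes1))/d$ is at most
$$C\lambda^{-1/2}+\epsilon_1(\lambda)+2/\lambda+C\lambda^3e^{-\eta\lambda/2}+o(1).\qedhere$$
\end{proof}

We now finish the proof of Proposition \ref{prop:step}(1). Suppose that a linear combination of $\chi_0,\dots,\chi_{N-1}$ vanishes on $\tau_z\omega\cdot\Sigma_v$ for all $v\in\mathcal O$. By Lemma \ref{lem:scenery}(1), it vanishes on $\tau_z\omega\cdot\tau_z\cS(\Lambda)$. This has two consequences.

First, $V_{[0,N)}$ has the same dimension on $\Omega'$ as on $\Omega$. Second, the space $V_{[0,N)}\cap V_{[N+N',\infty)}$ on $\Omega'$ embeds in the direct sum, over $z$ and $\omega$, of the spaces $V\cap W$ above. By \eqref{eq:rate1}, \eqref{eq:rate2} and Lemmas \ref{lem:transverse} and \ref{lem:future},
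$$N\varrho_\nu(\Omega')\ge N\varrho_\nu(\Omega)-N'-CN\epsilon(\lambda)-o(N).$$
It remains to choose $\lambda$ large, and then $\ell$ large. \qed

\section{Groups with two nilpotent layers. Proof of Theorem B}

\subsection{Comparison of two measures on a virtually nilpotent group}

We recall the Gaussian estimates of Hebisch and Saloff-Coste \cite[Theorem 5.1]{HS}. Let $\Gamma$ have polynomial growth of degree $D$, and let $\nu$ be admissible with $\nu(1)>0$. Then for $n\ge1$ and $s$ in a fixed finite generating set,
\begin{gather*}
|\nu^{*n}(gs)-\nu^{*n}(g)|\le Cn^{-(D+1)/2}e^{-|g|^2/(Cn)},\\
\nu^{*n}(g)\ge C^{-1}n^{-D/2}e^{-C|g|^2/n}\quad\text{if }|g|\le n/C.
\end{gather*}
The measure enters the constant only through a finite set containing its support and a lower bound for its values on a generating set containing $1$. So the constant can be chosen uniformly on the segment between two such measures. By symmetry of $\nu$, the first estimate also holds for left translation by $s$. Since $\nu^{*n}$ is supported in a ball of radius $O(n)$, we obtain, for a large integer $K$ and all $n\ge0$,
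\begin{equation}\label{eq:gradient}
|\nu^{*n}(s^{-1}g)-\nu^{*n}(g)|\le C(n+1)^{-1/2}\,\nu^{*K(n+1)}(g).
\end{equation}

\begin{proposition}\label{prop:compare}
In the setting of Subsection \ref{sec:F}, let $\Gamma$ be virtually nilpotent, and let $\nu_0,\nu_1$ be admissible measures on $\Gamma$ charging $1$. Then $h_\zeta(\nu_1,\theta)\le Ch_\zeta(\nu_0,\theta)$, where $C$ depends only on $\nu_0,\nu_1,\theta$.
\end{proposition}

\begin{proof}
Put $\dot\nu=\nu_1-\nu_0$ and $\nu=\nu_0+t\dot\nu$, for $0\le t\le1$. Stop the marking walk before each step with a small probability $\epsilon$. Let $\cT$ be its multiset of marks, and let $\cT'$ be an independent copy. Put $h_\epsilon(t)=\E D_1F(\cT)$. This tends to $h_\zeta(\nu,\theta)$ as $\epsilon\to0$. By Gronwall's inequality, it is enough to prove that $|h_\epsilon'|\le Ch_\epsilon$, with $C$ independent of $\epsilon$ and $t$.

The expected number of marks at $a$ is
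$$\cG(a)=\kappa\sum_{n\ge0}z^n\nu^{*n}(a),\qquad\kappa=\frac{(1-\epsilon)\theta}{1-(1-\epsilon)\theta},\quad z=\frac{(1-\epsilon)(1-\theta)}{1-(1-\epsilon)\theta}.$$
Add the marks one at a time, from the last to the first. By the Markov property, every function $\Theta$ of multisets with bounded increments satisfies
\begin{equation}\label{eq:telescope}
\E\Theta(g\cT)-\Theta(\emptyset)=\sum_a\cG(g^{-1}a)\,\E D_a\Theta(a\cT).
\end{equation}
In particular $\E F(\cT)=\theta(1-\epsilon)\epsilon^{-1}h_\epsilon$. Define
$$\sigma(g)=-\E D_1D_gF(\cT+g\cT')\ge0,\qquad\psi(g,g')=\E\big[F(g\cT)+F(g'\cT')-F(g\cT+g'\cT')\big].$$
Applying \eqref{eq:telescope} to $\cT'$, and then also to $\cT$, we get
\begin{gather}
\sum_a\cG(g^{-1}a)\sigma(a)=\E\big[D_1F(\cT)-D_1F(\cT+g\cT')\big]\le h_\epsilon\qquad\text{for all }g,\label{eq:potential}\\
\psi(g,g')=\sum_{a,a'}\cG(g^{-1}a)\,\cG(g'^{-1}a')\,\sigma(a^{-1}a').\label{eq:psi}
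\end{gather}

Now differentiate $\E F(\cT)$ in $t$, one step at a time, as in the Margulis--Russo formula. Since $\nu$ is symmetric, the part of the trajectory before the differentiated step, read backwards, is again a marking walk. Summing over the lengths of the two parts gives
$$h_\epsilon'=\frac{1-\theta}\theta\sum_s\dot\nu(s)\,\E F(\cT+s\cT')=\frac{1-\theta}{2\theta}\sum_s\dot\nu(s)\big[\psi(1,1)+\psi(s,s)-\psi(1,s)-\psi(s,1)\big].$$
The second equality holds because $\sum_s\dot\nu(s)=0$, and $\psi$ is symmetric and left invariant. By \eqref{eq:psi}, the bracket equals
$$\sum_{a,a'}\big(\cG(s^{-1}a)-\cG(a)\big)\big(\cG(s^{-1}a')-\cG(a')\big)\,\sigma(a^{-1}a').$$
Put $\sigma_n=\sum_g\nu^{*n}(g)\sigma(g)$. Since $\sum_{i+j=n}(ij)^{-1/2}$ is bounded, \eqref{eq:gradient} gives
$$|h_\epsilon'|\le C\sum_{i,j\ge1}\frac{z^{i+j}}{\sqrt{ij}}\,\sigma_{K(i+j)}\le C\sum_{n\ge0}z^{n/K}\sigma_n .$$

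Finally, average \eqref{eq:potential} over $g\sim\nu^{*m}$. This gives $\kappa\sum_nz^n\sigma_{m+n}\le h_\epsilon$ for all $m\ge0$. So the sum of $\sigma_n$ over any interval of length $\lceil(1-z)^{-1}\rceil$ is at most $Ch_\epsilon$. From one such interval to the next, $z^{n/K}$ decreases by a factor of at least $e^{1/K}$. Hence $|h_\epsilon'|\le Ch_\epsilon$.
\end{proof}

\subsection{Proof of Theorem B}

We use induction on the nilpotency class of $N$. If $N$ is trivial, then $G$ has polynomial growth and all admissible measures are Liouville. Otherwise let $M$ be the centre of $N$. It is normal in $G$, and $\Gamma=G/N$ acts on it.

Let $\mu,\mu'$ be admissible, with $\mu$ Liouville. The image of $\mu$ in $G/M$ is Liouville, and by induction so is the image of $\mu'$. So it is enough to show that bounded $\mu'$-harmonic functions are invariant under each $m\in M$.

Let $\zeta$ be uniform on the set $\{0,m,-m\}$. Add an atom at the identity to $\mu$ and to $\mu'$, and pass to convolution powers which charge $m$. The first measure is still Liouville, and harmonic functions of the second remain harmonic. For small $\theta$, both measures have the form required in Lemma \ref{lem:entropy}, with measures $\nu_0$ and $\nu_1$ on $\Gamma$ which charge $1$. By part (1) of that lemma, $h_\zeta(\nu_0,\theta)=0$. By Proposition \ref{prop:compare}, $h_\zeta(\nu_1,\theta)=0$. Part (2) of the lemma gives the required invariance. \qed

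\end{document}
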